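# Poisson statistics for the lowest eigenvalues of the Stokes operator in a random domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article determines the joint limit law of the lowest eigenvalues of the Stokes operator in a cube of side $t\to\infty$ in $\mathbb R^d$, $d\ge2$, containing independent solid grains. On the scale $(\ln t)^{-1-2/d}$ the eigenvalues converge to a Poisson process, so the principal eigenvalue (PE) has Gumbel fluctuations. Each low eigenfield concentrates in a single cavity, where it approaches an optimizer of the Faber–Krahn problem for solenoidal fields. The proof uses no information on the shape, regularity or multiplicity of these optimizers.

## 1. Introduction

The subject of this article is the bottom of the Stokes spectrum in the pores of a large sample of disordered material. Let $d\ge2$ and $Q=(-\frac12,\frac12]^d$. The grain $W$ is the closure of a Lipschitz domain, and it lies in the interior $Q^0$ of $Q$. Each site of $\mathbb Z^d$ is vacant with probability $p\in(0,1)$, independently of the others, and $\omega$ is the set of occupied sites. The flow domain is
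$$F_t=tQ^0\setminus(\omega+W).$$
Let $\lambda_{t,1}\le\lambda_{t,2}\le\cdots$ be the eigenvalues of the form $\|\nabla v\|^2$ on solenoidal fields of $\mathbf H^1_0(F_t)$, and let $u_{t,k}$ be orthonormal eigenfields. Put $\nu=\ln(1/p)$ and define $\mathcal S$ and $R=R(t)$ by
$$\mathcal S=\inf\Big\{\frac{\|\nabla U\|^2}{\|U\|^2}:\ U\in\mathbf H^1(\mathbb R^d),\ \operatorname{div}U=0,\ |\{U\ne0\}|=1\Big\},\qquad \nu\mathcal S^{d/2}R^d=d\ln t. \tag{1.1}$$
Yurinsky proved that $R^2\lambda_{t,1}\to1$ in probability (see [14] and the references there).

*Limit law for the lowest eigenvalues*

Let $\mathfrak M$ be the set of solenoidal $U$ with $\|U\|=\|\nabla U\|=1$ and $|\{U\neq0\}|=\mathcal S^{d/2}$. These are the rescaled minimizers in (1.1).

**Theorem 1.1.** *There exist numbers $E_t\sim R^{-2}$ and random points $x_{t,j}$ such that the following holds for each fixed $k$ as $t\to\infty$.*

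(a) *The pairs*
$$\Big(\frac{x_{t,j}}t,\ \frac{d^2\ln t}{2}\Big(\frac{\lambda_{t,j}}{E_t}-1\Big)\Big),\qquad j=1,\dots,k,$$
*converge jointly in law to the $k$ lowest points of the Poisson process on $Q\times\mathbb R$ with intensity $dx\,e^s ds$.*

(b) *The $L^2$-distance from $R^{d/2}u_{t,k}(x_{t,k}+R\,\cdot)$ to $\mathfrak M$ tends to zero in probability.*

In particular,
$$\mathbf P\Big\{\lambda_{t,1}>E_t\Big(1+\frac{2s}{d^2\ln t}\Big)\Big\}\to\exp(-e^s),$$
and the normalized gap $\frac12d^2R^2\ln t\,(\lambda_{t,2}-\lambda_{t,1})$ converges in law to a standard exponential variable. The centering $E_t$ is defined as a quantile, and no expansion of it beyond the first order is claimed.

*Earlier work*

The first-order theory for the Laplacian is due to Sznitman [10]. For Poissonian obstacles he later obtained a lower bound of order $(\ln t)^{-1-2/d}$ for the spectral gap and suggested that this order is exact [11]. Ding and Xu [4] raised the problem of the extremal process of PE's among Bernoulli obstacles. Biskup and König [2] proved Poisson convergence for Schrödinger operators with doubly exponential potentials; see also the survey [1].

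These works rely on positivity and on knowledge of the optimal profile, and both are missing here. Henrot, Mazari-Fouquer and Privat [6] showed that for $d=3$ an optimal set exists and is not a ball. The PE of the ball is triple, and they prove simplicity for an optimal set only assuming that it is smooth. In addition, the pressure couples distant cavities.

*Tail of the PE in a periodic box*

Let $L$ be a power of two with $\ln L\asymp(\ln R)^{d+5}$, and consider the same model on the torus of side $L$. Put
$$h_0=\tfrac12d^2\ln t\asymp R^d,\qquad \beta=h_0R^{-2}.$$
The *level* of an eigenvalue $\lambda$ is $\beta/\lambda$. Let $M\ge M^{(2)}$ be the two highest levels on the torus. Most of the work goes into the following theorem.

**Theorem 1.2.** *If $h=h(t)\sim h_0$, then for each $s\in\mathbb R$*
$$\frac{\mathbf P\{M\ge h+s\}}{\mathbf P\{M\ge h\}}\to e^{-s},\qquad \mathbf P\{M^{(2)}\ge h-R^{1/10}\mid M\ge h\}\to0 .$$

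The first assertion says that $\Phi(h)=-\ln\mathbf P\{M\ge h\}$ has slope one on the unit scale. Section 2 finds this slope on a coarse scale, by averaging unit translations of pieces of the medium. Section 3 transfers it to the unit scale. The transfer uses a relation between the slope and the frequencies of local patterns of grains along the wall of the cavity. The same relation forces two nearly degenerate eigenfields to react equally to every local change of the wall. This is impossible because the interaction of two grains is anisotropic, and the second assertion follows. Theorem 1.1 is deduced in Section 4. The appendices contain two analytic lemmas.

Several ideas are borrowed. Comparison of tails by dilating the medium appears in [11], and by adding or removing obstacles in [3]. Reading a slope from the numbers of available flips is the "broad histogram" idea of computational physics [9]. The final reduction to independent boxes follows the scheme of [2].

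*Notation*

A site $z$ is identified with the cell $z+Q$, and $\operatorname{Dist}$ is the distance in the maximum norm. *Grid cubes* belong to a fixed dyadic hierarchy of unions of cells; their sides are tacitly rounded to powers of two. The norms of $L^2$ and $L^2(A)$ are $\|\cdot\|$ and $\|\cdot\|_A$. The scalar product is $\langle\cdot,\cdot\rangle$, and $[u,v]=\int\nabla u:\nabla v$.

Constants $c,C$ depend on $d,p,W$. The letter $\Lambda$ denotes a fixed power of $\ln R$, and $\Gamma$ a quantity of size $R^{o(1)}$. All of these may change from line to line. Further, $b\asymp\ln L$ is a power of two and $\Theta=R^{1/10}$. Subsequences are not relabeled.

A *field* is a solenoidal $H^1$ vector field. It is *free* in an open set if it solves the homogeneous Stokes system there; it is then biharmonic. The space $\mathbf V_\omega$ consists of the fields on the torus that vanish on $\omega+W$, and $G_\omega$ is the corresponding Green operator. For $f\in L^2$ put $A_\omega=\beta G_\omega$, $u_\omega(f)=\sqrt\beta\,G_\omega f$, and
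$$M_f(\omega)=\langle f,A_\omega f\rangle=\|\nabla u_\omega(f)\|^2=\max_{v\in\mathbf V_\omega}\big(2\sqrt\beta\langle f,v\rangle-\|\nabla v\|^2\big). \tag{1.2}$$
Then $M=\max_{\|f\|=1}M_f$. If $f_1$ is a maximizer, $u=u_\omega(f_1)$ is called the *ground state*. With $\lambda=\beta/M$ it satisfies $\sqrt\beta f_1=\lambda u$ and $\|\nabla u\|^2=\lambda\|u\|^2=M$.

Four standard tools are used.

*Poincaré inequalities.* If $A$ is a subset of a cube $B$ of side $s$, then
$$\|v\|_B^2\le C|B||A|^{-1}\big(\|v\|_A^2+s^2\|\nabla v\|_B^2\big). \tag{1.3}$$
If $v$ vanishes on a grain within distance $s\ge2$ of $z$, then $\|v\|^2_{H^1(z+Q)}\le C\ln s\,\|\nabla v\|^2$.

*Solenoidal cutoff.* Let $O$ be the shell between concentric cubes of sides $\varrho$ and $2\varrho$, and let $\chi$ be a standard cutoff across it. Bogovskii's operator $\mathcal B$ of $O$ maps $L^q$ to $W_0^{1,q}$ for $1<q<\infty$ ([5], Section III.3). For a field $v$, the field $v^\circ=\chi v-\mathcal B(v\cdot\nabla\chi)$ equals $v$ inside the shell and zero outside it. For any $Z\subset O$,
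$$\|v^\circ-\chi v\|_{H^1}\le C\|v\|_{O\setminus Z}+C\big(\varrho^{-1}+(|Z|/\varrho^d)^{1/(2d)}\big)\|v\|_O . \tag{1.4}$$
To see this, estimate the $L^2$ norm of the contribution of $Z$ by Sobolev's and Hölder's inequalities with $1/q=1/2+1/(2d)$.

*Restriction to a cell* (cf. Tartar [12]). Fix concentric cubes with $W\subset Q_1\Subset Q_2\Subset Q_3\Subset Q^0$, and let $\Sigma=Q_3\setminus Q_2$. The same construction gives a field $T_zv$ that equals $v$ on $z+Q_2$, vanishes outside $z+Q_3$, and satisfies $\|T_zv\|_{H^1(z+\Sigma)}\le C\|v\|_{H^1(z+\Sigma)}$.

*Propagation of smallness* [7]. If $v$ is biharmonic in a connected open set $O$ containing a ball $B$ and a compact set $O'$, then
$$\|v\|_{C^1(O')}\le C\|v\|_B^\alpha\|v\|_O^{1-\alpha}, \tag{1.5}$$
where $C$ and $\alpha\in(0,1)$ depend on the geometry only.

## 2. Tail of the PE on a coarse scale

### 2.1. Logarithmic asymptotics

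Let $D_s$ be the union of the vacant grid cubes of side $s$, and let $D=D_b$. By (1.3),
$$\|v\|^2_{D_s^c}\le Cs^{d+2}\|\nabla v\|^2_{D^c_s},\qquad v\in\mathbf V_\omega. \tag{2.1}$$
Since $b^d\gg\ln L$, counting the choices of vacant cubes gives, for any cube $\mathcal C$ of side at least $s$,
$$\mathbf P\{|D|\ge m\}\le e^{-(\nu-o(1))m},\qquad \mathbf P\{|D_s\cap\mathcal C|\ge m\}\le e^{C|\mathcal C|s^{-d}-\nu m}. \tag{2.2}$$
The next lemma is a form of concentration-compactness [8].

**Lemma 2.1.** *Let $U_n$ be fields on tori whose sides tend to infinity. Suppose that $\|U_n\|=1$, $\|\nabla U_n\|^2\le E+o(1)$, and $\|U_n\|_{Z_n^c}\to0$ for some sets with $|Z_n|\le m+o(1)$. Then $E\ge\mathcal Sm^{-2/d}$. In the case of equality, a subsequence of translates converges in $H^1$ to a field $U$ with $\|\nabla U\|^2=E$ and $|\{U\ne0\}|=m$.*

**Proof.** Partition the torus into cubes $B_j$ of about unit size, ordered by decreasing $|B_j\cap Z_n|$. This volume is at most $C/j$. By Hölder's and Sobolev's inequalities, the mass of $U_n$ outside the first $j$ cubes is at most $Cj^{-c}+o(1)$.

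Along a subsequence, group the indices $j$ into classes of cubes that stay at bounded mutual distance. Let $U^i$ be the weak limit seen from the $i$th class, and put $m_i=|\{U^i\ne0\}|$. Local convergence in $L^2$ gives $\sum\|U^i\|^2=1$ and $\sum m_i\le m$. Hence
$$E\ge\sum\|\nabla U^i\|^2\ge\mathcal S\sum m_i^{-2/d}\|U^i\|^2\ge\mathcal Sm^{-2/d}.$$
Equality leaves a single non-zero limit, which carries all the mass and all the energy. $\square$

**Lemma 2.2.** *$\Phi(xh_0)=(\frac2dx^{d/2}+o(1))h_0$, locally uniformly in $x>0$.*

**Proof.** By (2.1) and Lemma 2.1, the event $M\ge xh_0$ implies $|D|\ge((x\mathcal S)^{d/2}-o(1))R^d$. Now (2.2) bounds $\Phi$ from below.

Conversely, let $U$ be a field with $|\{U\ne0\}|=m$, and put $v=RU(\cdot/R)$. Let $Z$ be the union of the cells more than half covered by $\{v\ne0\}$. By Lebesgue's density theorem, $Z$ and $\{v\neq0\}$ differ by volume $o(R^d)$. Since $\nabla U=0$ a.e. on $\{U=0\}$, (1.3) gives $\|v\|^2_{H^1(Z^c)}=o(R^d)$.

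Cut $v$ off with $\varrho=L/8$ and subtract $\sum_{z\notin Z}T_zv^\circ$. By (1.4), this changes the Rayleigh quotient by a factor $1+o(1)$. The result belongs to $\mathbf V_\omega$ whenever $Z$ is vacant, which has probability at least $p^{(m+o(1))R^d}$. It remains to optimize over $U$. $\square$

### 2.2. Contact levels and typical configurations

Let $1\le y=o(R^d)$. Call $\Phi$ *resolved at scale $y$* if
$$\Phi(h+Y)=\Phi(h)+Y+o(|Y|+y)\quad\text{whenever } h\sim h_0,\ Y=o(R^d).$$

**Lemma 2.3.** *If $\Phi$ is not resolved at scale $y$, then along a subsequence there exist $h\sim h_0$ and constants $\delta>0$ and $\theta\in(\frac12,2)\setminus\{1\}$ such that*
$$\Phi(h+Y)\ge\Phi(h)+\theta Y,\qquad |Y|\le\delta y, \tag{2.3}$$
$$\Phi(h+Y)\ge\Phi(h)+Y/2-1,\qquad 0\le Y\le h_0. \tag{2.4}$$

Such an $h$ is called a *contact level* of scale $y$.

**Proof.** The function $\Phi$ is non-decreasing and lower semicontinuous. For some small $\gamma>0$ there are $h_1,h_2\sim h_0$ with $Y_1=h_2-h_1\ge\gamma y$ such that $\Phi(h_2)-\Phi(h_1)$ is at most $(1-3\gamma)Y_1$ or at least $(1+3\gamma)Y_1$.

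In the first case take $\theta=1-\gamma$, and let $h$ minimize $\Phi(h)-\theta h$ on $[h_1,3h_0]$. Lemma 2.2 gives $h\sim h_0$. Comparison with $h_2$ and monotonicity give $h-h_1\ge\gamma Y_1$. Both inequalities follow.

Suppose now that the first case does not occur for any $\gamma$ or any subsequence. Take $\theta=1+\gamma$ and minimize on $[h_0/2,h_2+\gamma Y_1]$. Again $h\sim h_0$, and comparison with $h_1$ gives $h\le h_2$. This proves (2.3), and hence (2.4) for $Y\le\delta y$. For larger $Y$, (2.4) follows from the absence of the first case and Lemma 2.2. $\square$

A *move* is a pair of random procedures on configurations, forward and backward, each of which is allowed to fail. Suppose that the forward procedure leads from $\omega$ to $\omega'$ along a path $\gamma$ with probability $K(\omega,\gamma)$, and the backward procedure retraces $\gamma$ with probability $K^*(\omega',\gamma)$. The *cost* of $\gamma$ is
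$$\ln\frac{\mathbf P(\omega)K(\omega,\gamma)}{\mathbf P(\omega')K^*(\omega',\gamma)}.$$
Suppose that from each $\omega$ in an event $\mathcal A$ the move reaches $\{M\ge h'\}$ at cost at most $c$, with probability at least $\kappa$. Summing over paths gives
$$\kappa\,\mathbf P(\mathcal A)\le e^{c-\Phi(h')}. \tag{2.5}$$
The moves in Lemmas 2.5, 3.3 and 3.5 depend on discrete data. Each is assigned a description length $\iota$, so that $\sum e^{-\iota}\le1$ over all these moves and all values of their parameters.

From here to the end of Section 3, $h\sim h_0$ satisfies (2.4). A configuration with $M\ge h$ is *typical* if it has the following properties.

(i) $|D|\le(\mathcal S^{d/2}+o(1))R^d$. Moreover, $|D_s\cap\mathcal C|\le(\mathcal S^{d/2}+o(1))R^d+C|\mathcal C|s^{-d}$ for all $s$ and all cubes $\mathcal C$ of side at least $s$.

(ii) If one of the above moves surely takes $\omega$ to $\{M\ge h'\}$, $h'\le3h_0$, at cost at most $c$, then
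$$\Phi(h'-1)\le\Phi(h)+c+\iota+C\ln R. \tag{2.6}$$

(iii) For each cube $\mathcal C$ and each set of sites $J\subset\mathcal C$,
$$M(\omega\setminus J)\le h+C\ln L+C|J|\ln(e|\mathcal C|/|J|),$$
provided the right-hand side is at most $h+h_0$. In particular, $M\le h+C\ln L$.

Given $M\ge h$, the configuration is typical with probability $1-o(1)$. Indeed, (i) follows from (2.2). For (ii), sum (2.5) over the moves and over integer values of $h'$. For (iii), sum over $\mathcal C$ and $J$ the bound
$$\mathbf P\{M(\omega\setminus J)\ge h+Y\}\le p^{-|J|}e^{-\Phi(h+Y)}\le p^{-|J|}e^{1-Y/2-\Phi(h)}.$$

For the ground state $u=u_\omega(f_1)$ put
$$e_z=\|u\|^2_{H^1(z+Q)},\qquad a_z=M_{f_1}(\omega\setminus\{z\})-M_{f_1}(\omega\cup\{z\}).$$
The following substitute for the maximum principle and Harnack's inequality is proved in Appendix A.

**Lemma 2.4.** *Let $\omega$ be typical.*

(a) *Let $f$ be a unit eigenfunction of $A_\omega$ with eigenvalue $M-Y\ge h_0/2$, and let $v=u_\omega(f)$. Then for all $z$*
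$$\|v\|_{z+Q}\le CR+\Lambda\sqrt Y,\qquad \|\nabla v\|^2_{z+Q}\le\Lambda(1+Y).$$
*For all but $\Lambda\Theta$ sites, $\|\nabla v\|^2_{z+Q}\le\Lambda(1+Y/\Theta)$.*

(b) *One has $e_z\le\Lambda(1+\operatorname{Dist}(z,\omega))^2$. For $2\le s\le R$ and each cube $\mathcal C$ of side at least $R$,*
$$\int_{\mathcal C\cap\{\operatorname{Dist}(\cdot,\omega)\le s\}}|u|^2\le C|\mathcal C|s^2\ln s .$$

(c) *One has $a_z\le\Lambda e_z$. There is a constant $\alpha>0$ such that, if $\operatorname{Dist}(z,z')\le1$,*
$$e_{z'}\le\Lambda(1+\operatorname{Dist}(z,\omega))^2(a_z+R^{-2})^\alpha.$$

### 2.3. Translations of cubes

The lattice cannot be dilated. To first order, however, a dilation is a superposition of unit translations of cubes, and one of these must be at least as profitable as their average.

**Lemma 2.5.** *Let $h$ be a contact level of scale $y$. Let $n\to\infty$, $r\le R$ and $(n^{d+1}R/r)^2\le w=R^{o(1)}$, and suppose that $\Lambda r^{d-1}=o(y)$ for every $\Lambda$. Then no sequence of typical configurations satisfies*
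$$\sum_{z\in\mathcal C,\ \operatorname{Dist}(z,\omega)\le3w}e_z\le\frac{R^d}{w^2}\quad\text{for all cubes }\mathcal C\text{ of side }10nR. \tag{2.7}$$

**Proof.** Suppose that such a sequence exists. By (i) and Lemma 2.1, one can choose the origin and a subsequence so that $R^{-1}u(R\,\cdot)$ converges in $H^1$ to a multiple of some $U\in\mathfrak M$. Put $\mathcal C=10nRQ$ and $\mathcal C_0=nRQ$. Then
$$\int_{\mathcal C_0^c}(|\nabla u|^2+\lambda|u|^2)=o(R^d),\qquad |D_w\cap\mathcal C_0|\sim|D_w\cap\mathcal C|\sim\mathcal S^{d/2}R^d. \tag{2.8}$$
The volumes are bounded from above by (i). They are bounded from below because, by (2.1), the rescaled set $D_w$ asymptotically covers $\{U\ne0\}$.

(a) *The moves.* Let $\pm$ be the sign of $\theta-1$. Take $\mathbf e=\pm\mathbf e_i$, where $\mathbf e_i$ is a coordinate vector, and a cube $B=x+rQ$. Translate the configuration of $B$ by $\mathbf e$, overwriting the front layer $(B+\mathbf e)\setminus B$. In the back layer $B\setminus(B+\mathbf e)$, leave the sites of $D_w$ vacant and sample the others afresh. The backward procedure translates back and restores the front layer by the same rule.

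The traces of $D_w$ on the two layers are part of the data, so $\iota\le C(r/w)^{d-1}+\Lambda$. Every outcome $\omega'$ has cost
$$c_B=\nu\sum_{z\in D_w}\big(1_B(z)-1_B(z-\mathbf e)\big)=O(r^{d-1}).$$

(b) *The test field.* Choose a regularized distance $\rho\asymp\min\{w+\operatorname{Dist}(\cdot,\omega),r\}$ with $\rho\le r$ and $|\nabla\rho|+\rho|\nabla^2\rho|\le C$. Let $\chi=\chi_B$ be the mollification of $1_B$, at the variable radius $\rho(x)$, by a non-negative radial kernel. Then $|\nabla^j\chi|\le C\rho^{-j}$ for $j=1,2$. These derivatives are supported in the layer $\mathcal T_B=\{\operatorname{Dist}(\cdot,\partial B)\le C\rho\}$.

Put $u'=u(\cdot-\mathbf e)$, $\dot u=u'-u$ and $\bar u=\int_0^1u(\cdot-s\mathbf e)\,ds$. The antisymmetric matrix $\Psi=\mathbf e\otimes\bar u-\bar u\otimes\mathbf e$ has divergence $\dot u$. Therefore
$$v=u+\operatorname{div}(\chi\Psi)=(1-\chi)u+\chi u'+\Psi\nabla\chi$$
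is solenoidal. Its gradient is $(1-\chi)\nabla u+\chi\nabla u'+\zeta$, where $\zeta=\dot u\otimes\nabla\chi+\nabla(\Psi\nabla\chi)$.

The field $v$ vanishes on the grains of $\omega'$ outside $\mathcal T_B$. The remaining grains lie within distance $w$ of $\omega$; subtract $T_zv$ for each of them. By (1.2) and convexity of the square,
$$M(\omega')\ge M+\mathcal G(\chi_B)-\mathcal R_B, \tag{2.9}$$
where
$$\mathcal G(\chi)=2\lambda\int u\cdot(\chi\dot u+\Psi\nabla\chi)-\int\chi\,(|\nabla u'|^2-|\nabla u|^2)-2\int\nabla u:\zeta$$
is linear in $\chi$. The remainder is $\mathcal R_B=C\sum_{z\in\mathcal T_B}\mathfrak r_z$, with
$$\mathfrak r_z=\|\nabla\dot u\|^2_{z+Q}+\rho(z)^{-2}\|\nabla u\|^2_{z+Q}+\rho(z)^{-4}\|u\|^2_{z+Q}+e_z1\{\operatorname{Dist}(z,\omega)\le2w\}.$$

(c) *Averaging.* Let $X_i(x)=(x_i+3nR)\eta(x/(nR))$, where $\eta\ge0$ is smooth, equals one on $2Q$ and vanishes outside $4Q$. Integrate over the cubes $B=x+rQ$ with the measure $dm_i=r^{-d}X_i(x)\,dx$. Its mass is at most $C(nR)^{d+1}r^{-d}$, so $\int\iota\,dm_i=o(R^d)$.

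The functions $\int1_B\,dm_i$ and $\tilde X_i=\int\chi_B\,dm_i$ vanish outside $\mathcal C$ and equal $x_i+3nR$ near $\mathcal C_0$. Their first derivatives are $O(1)$ and their second derivatives are $O(1/R)$. By (2.8),
$$\sum_i\int c_B\,dm_i=\pm d\nu\mathcal S^{d/2}R^d+o(R^d)=\pm2h_0+o(R^d).$$

To evaluate $\mathcal G(\tilde X_i)$, use (2.8) and note that $\nabla(\bar u-u)$ and $\dot u\pm\partial_iu$ have norms $o(R^{d/2})$, by the $H^1$ convergence. On $\mathcal C_0$ the sum over $i$ of $\Psi\nabla\tilde X_i$ is $\pm(1-d)\bar u$. Hence the terms containing $\Psi$ cancel up to $o(R^d)$, because $\lambda\|u\|^2=\|\nabla u\|^2$. Since $2u\cdot\dot u=|u'|^2-|u|^2-|\dot u|^2$, the two terms containing undifferentiated $\chi$ cancel for the same reason. What remains is
$$\sum_i\mathcal G(\tilde X_i)=\pm2\sum_i\|\partial_iu\|^2+o(R^d)=\pm2h_0+o(R^d).$$

The cubes with $z\in\mathcal T_B$ have $m_i$-measure at most $CnR\rho(z)/r$. Away from the grains $\Delta(\Delta+\lambda)u=0$, so interior estimates give $\int\rho^2|\nabla^2u|^2\le CM$ over $\{\operatorname{Dist}(\cdot,\omega)\ge w/2\}$. Together with (2.7) and Lemma 2.4(b), summed over dyadic $s\ge w$, this yields
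$$\int\mathcal R_B\,dm_i\le\frac{CnR}r\sum_{z\in\mathcal C}\rho(z)\mathfrak r_z\le\frac{CnR}r\Big(\frac{|\mathcal C|\ln w}{w}+\frac{R^{d+2}}{r^3}\Big)=o(R^d).$$

(d) *Selection.* Put $Y_B=\mathcal G(\chi_B)-\mathcal R_B-1$. The total integral of $\theta Y_B-c_B-\iota-C\ln R$ equals $2|\theta-1|h_0+o(R^d)$. So for some $i$ and $B$
$$\theta Y_B>c_B+\iota+C\ln R. \tag{2.10}$$
This $B$ lies within distance $3r$ of $\omega$. Otherwise $\omega'=\omega$ and $c_B=0$, and (2.9) gives $Y_B<0$.

By Lemma 2.4, therefore, $\|u\|_{z+Q}\le\Lambda\rho(z)$ and $\|\nabla u\|_{z+Q}\le\Lambda$ on $B\cup\mathcal T_B$. After moving the difference onto $\chi$ in the second term of $\mathcal G$, one finds
$$\mathcal G(\chi_B)\le\Lambda r^d/R+\Lambda\int_{\mathcal T_B}\rho^{-1}\le\Lambda r^{d-1}.$$
With (2.10) this shows that $|Y_B|\le\Lambda r^{d-1}=o(y)$. But (2.6), (2.9) and (2.10) give $\Phi(h+Y_B)<\Phi(h)+\theta Y_B$, contrary to (2.3). $\square$

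**Corollary 2.6.** *$\Phi$ is resolved at scale $R^{d-1/2}$.*

**Proof.** Otherwise take typical configurations at a contact level whose rescaled ground states converge in $H^1$, with limit $U$. Fix $w$. By (1.3), the $7w$-neighborhood of $\omega$ carries a vanishing fraction of the mass, so its rescaled trace on $\{U\ne0\}$ vanishes in measure. Hence it carries energy $o(R^d)$, and the sum in (2.7) is $o(R^d)$. Thus (2.7) holds if $w\to\infty$ slowly enough. This contradicts Lemma 2.5 with $r=R$ and $n=w^{1/(2d+2)}$. $\square$

## 3. Tail of the PE on the unit scale

### 3.1. Local changes of the configuration

Let $K$ be either $0$ or $K_*=\lfloor(\ln\ln R)^{10}\rfloor$. The *block* $[z]$ is the union of the cells whose centers lie within Euclidean distance $K$ of $z$. A *pattern* $\pi$ is a configuration of the block $[0]$, and $\omega^{z,\pi}$ is $\omega$ with $\pi$ installed in $[z]$. The quadratic form
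$$a_z^{\pi,\pi'}(f)=M_f(\omega^{z,\pi})-M_f(\omega^{z,\pi'})$$
does not depend on the pattern that $\omega$ shows in $[z]$.

Fix a power of two $\ell=R^{o(1)}$ with $\ell\ge b$. A site $z$ is *anchored* if there is a grain outside $[z]$ within distance $\ell$ of $z$. If $v$ vanishes on that grain, then
$$\|v\|_{H^1([z])}\le\Gamma\|\nabla v\|_{z+(2\ell+1)Q}. \tag{3.1}$$
Sums over $z$ in this section run over anchored sites. Put
$$m_z(f)=\|u_\omega(f)\|_{H^1([z])}+\sqrt\beta\,\|f\|_{[z]},\qquad T_{[z]}=\sum_{z'\in[z]}T_{z'}.$$

**Lemma 3.1.** *Let $J$ be a set of anchored sites at mutual distances greater than $3\ell$. Let $\omega'$ arise from $\omega$ by only adding, or only removing, grains in their blocks.*

(a) *One has $S^2:=|M_f(\omega)-M_f(\omega')|\le\Gamma\sum_{z\in J}m_z(f)^2$.*

(b) *If $z$ is anchored and $\operatorname{Dist}(z,J)>3\ell$, then passing from $\omega$ to $\omega'$ changes $a_z^{\pi,\pi'}(f)$ by at most*
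$$\Gamma\big(t_zm_z(f)^2+s_zm_z(f)+s_z^2\big).$$
*Here $\sum t_z^2\le\Gamma|J|$, $\sum s_z^2\le\Gamma S^2$ and $s_z\le t_zS$. The numbers $t_z$ do not depend on $f$, and they increase with the set of changes.*

**Proof.** Write $v=u_\omega(f)$ and $v'=u_{\omega'}(f)$. One of $\mathbf V_\omega,\mathbf V_{\omega'}$ contains the other. Let $\Pi$ be the $[\cdot,\cdot]$-orthogonal projection on their orthogonal difference. Then $v-v'$ lies in the range of $\Pi$, and $S=\|\nabla(v-v')\|$. The functional $l(g)=[v,g]-\sqrt\beta\langle f,g\rangle$ vanishes on $\mathbf V_\omega$.

(a) If grains are added, use the competitor $v-\sum_JT_{[z]}v\in\mathbf V_{\omega'}$. If they are removed, then $S^2=l(v-v')=l(\sum_JT_{[z]}(v-v'))$, and (3.1) applies.

(b) Put $s_z=\|v-v'\|_{H^1([z])}$. Let $t_z$ be the supremum of $\|g\|_{H^1([z])}$ over $g$ in the range of $\Pi$ with $\|\nabla g\|=1$. The bounds on $s_z$ follow from the definitions and (3.1), and so does $t_z\le\Gamma$.

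Such a $g$ is orthogonal to $g-\sum_JT_{[z]}g$. Hence its energy outside the changed blocks is at most $C\sum\|g\|^2_{H^1(z'+\Sigma)}$, the sum being over the cells of these blocks. Near each shell $z'+\Sigma$ the field $g$ is free. So the values of $g$ and $\nabla g$ at a point of a shell are linear functionals of norm at most $\Gamma$. Summing over an orthonormal basis of the range of $\Pi$ and using (3.1) gives $\sum t_z^2\le\Gamma|J|$.

It remains to compare the forms. The values of $m_z$ in the two configurations differ by at most $s_z$, so one may assume $\omega\subset\omega'$. With $T=T_{[z]}$, formula (1.2) gives
$$M_f(\omega)-M_f(\omega^{z,\pi})=\min_g\big(\|\nabla g\|^2+2l(Tg)\big).$$
The minimum is over fields that vanish on the grains outside $[z]$ and equal $-v$ on the grains of $\pi$. The minimizer satisfies $\|\nabla g\|\le\Gamma m_z(f)$. The field
$$g'=g-(1-T)\Pi(1-T)g=(g-\Pi g)+\Pi Tg+T\Pi(1-T)g$$
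vanishes on the grains of $\omega'$ outside $[z]$ and agrees with $g$ on the cubes $z'+Q_2$ of $[z]$. Moreover, $\|\nabla g'\|\le(1+\Gamma t_z)\|\nabla g\|$.

Thus $g'+T(v-v')$ competes in the problem for $\omega'$, whose linear term differs from $l(T\cdot)$ by $[v-v',T\cdot]$. Conversely, subtracting $T(v-v')$ from the minimizer for $\omega'$ gives a competitor for $\omega$. These two comparisons prove the estimate. $\square$

Let $\omega$ be typical and $\varrho\ge R^{1/2}$. Consider the grid cubes of side $\varrho$ that are more than half covered by $D$. Let $I_\varrho$ be the $L^2$ projection on the vector functions that are constant on each of these cubes and zero elsewhere. By (i) and (1.3),
$$\operatorname{rank}I_\varrho\le C(R/\varrho)^d,\qquad\|v-I_\varrho v\|\le C\varrho\|\nabla v\|\quad\text{if }\|v\|_{D^c}\le\Gamma\|\nabla v\|. \tag{3.2}$$
Taking $\varrho=cR$ shows that $A_\omega$ has a bounded number of eigenvalues above $h_0/2$. Let $\mathcal E$ be the span of the eigenfunctions with eigenvalues at least $h-\Theta$, and put $\mathcal H=1+(M-A_\omega)/\Theta$.

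**Lemma 3.2.** *For unit $f\in\mathcal E$ one has $\sum_z(m_z(f)^2-\Gamma)_+\le\Gamma\Theta^2$. All but $R^{d-3/2}$ anchored sites satisfy*
$$m_z(f)^2\le\Gamma\langle f,\mathcal Hf\rangle\quad\text{for all }f\in L^2. \tag{3.3}$$

**Proof.** Lemma 2.4(a) and (3.1) give the first assertion. They also give (3.3) on the spectral subspace above $h_0/2$, with $\Gamma\Theta$ exceptions.

On the complementary subspace $\mathcal H\ge cR^d/\Theta$. Take $\varrho=R/\sqrt\Theta$. By (3.2), $m_z(f-I_\varrho f)^2\le\Gamma R^d\|f\|^2/\Theta$ for every $z$. Each unit vector $g$ satisfies $\sum_zm_z(g)^2\le\Gamma R^d$. Summing this over an orthonormal basis of the range of $I_\varrho$ shows that $m_z(I_\varrho f)^2\le R^d\|f\|^2/\Theta$ for all $f$, except at $\Gamma\Theta^{1+d/2}$ sites. $\square$

### 3.2. Frequencies of patterns

Fix a power of two $\varepsilon=R^{-o(1)}$ tending to zero, and put $\sigma=\varepsilon/b^2$. A *label* is a vector $x_z$ with at most four coordinates. Each coordinate has the form $a_z^{\pi,\pi'}(f)$, where the patterns and the unit vector $f\in\mathcal E$ do not depend on $z$. For a vector $\xi$ with coordinates in $\sigma\mathbb Z\cap[0,\Gamma]$ define
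$$\psi_z=\big(e^{-|x_z-\xi|/\sigma}-L^{-2d}\big)_+,\qquad N_\pi=\frac1{\mathbf P(\pi)}\sum_{z:\ [z]\text{ shows }\pi}\psi_z .$$
Note that $1/\mathbf P(\pi)\le\Gamma$, and that $\psi_z=0$ unless $|x_z-\xi|\le\varepsilon$.

**Lemma 3.3.** *Let $\omega$ be typical, and let the $i$th coordinate of the label be $a_z^{\pi,\pi'}(f)$ with $\pi\subset\pi'$. Suppose that for an integer $k\in[R^{d-7/6},R^{d-1/4}]$ and a constant $\vartheta\in(\frac12,2)$,*
$$\Phi(h+Y)\ge\Phi(h)+\vartheta Y-o(|Y|+\varepsilon k),\qquad|Y|\le k(\xi_i+1).$$
*Then, with $\Gamma$ independent of $k$,*
$$N_\pi\le e^{(\vartheta+o(1))\xi_i+C\varepsilon}(N_{\pi'}+\Gamma k), \tag{3.4}$$
$$N_{\pi'}\le e^{-(\vartheta-o(1))\xi_i+C\varepsilon}N_\pi+\Gamma k. \tag{3.5}$$

**Proof.** It suffices to treat the anchored sites of one coset of $4\ell\mathbb Z^d$ and then sum over the cosets. Changes in the blocks of these sites do not affect which sites of the coset are anchored.

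First make the labels describable by few data. Replace each vector $f$ occurring in the label by $\tilde f$, obtained from $I_\varrho f$, $\varrho=R^{2/3}$, by rounding its values to multiples of $R^{-2d}$. Describing these functions takes length $\Lambda R^{d/3}$.

Inequality (3.2) applies to $f$ and to every field that vanishes on the grains outside the blocks. Since $\|\nabla f\|\le C/R$, it follows that, whatever patterns the blocks show,
$$M_{f-\tilde f}\le C\beta\varrho^4R^{-2}\le CR^{d-4/3}. \tag{3.6}$$
Thus $\sum m_z(f-\tilde f)^2\le\Gamma R^{d-4/3}$. By Lemmas 3.1(a) and 3.2, the replacement changes all but $k$ labels by at most $\varepsilon\sigma$, and $\sum(m_z(\tilde f)^2-\Gamma)_+\le k$.

The forward procedure repeats the following step $k$ times. It chooses a site showing $\pi$, with probability proportional to its current weight computed from the vectors $\tilde f$, and installs $\pi'$ there. The backward procedure does the same with $\pi$ and $\pi'$ interchanged.

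At every stage Lemma 3.1 applies with $S^2\le\Gamma k$. So all but $\Gamma k$ labels remain within $C\varepsilon\sigma$ of their original values. If $N_\pi\le\Gamma k$, then (3.4) is trivial. Otherwise the procedure cannot fail. The weight of the chosen site is the same before and after its change, so the total cost is at most
$$k\ln\frac{N_{\pi'}+\Gamma k}{N_\pi-\Gamma k}+Ck\varepsilon .$$

The procedure lowers $M_{\tilde f}$ by $k(\xi_i+O(\varepsilon))$. The square root of this decrement is a seminorm in $\tilde f$, so by (3.6) the same estimate holds for $M_f$. Since $M_f(\omega)\ge h-\Theta$, the final level is at least $h-k(\xi_i+C\varepsilon)$. Also $\iota=o(\varepsilon k)$. Now (2.6) and the hypothesis give (3.4).

Exchanging the two procedures raises the level to at least $h+k(\xi_i-C\varepsilon)$ and gives (3.5). $\square$

For $K=0$ and the label $x_z=a_z$, write $N_0$ and $N_1$ for the counts of vacant and occupied sites.

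**Lemma 3.4.** *$\Phi$ is resolved at every scale $y=R^{d-1-o(1)}$.*

**Proof.** Otherwise take typical configurations at a contact level. Apply Lemma 2.5 with $n=\ln R$ and suitable $r=R^{1-o(1)}$, $w=R^{o(1)}$. It shows that (2.7) fails for some cube $\mathcal C$. By Lemma 2.4(b) and (c), there are then $R^{d-o(1)}$ sites of $\mathcal C$ within distance $3w$ of $\omega$ that have $a_z\ge1/\Gamma$.

From each such site walk toward the nearest grain. Stop at the first site that is occupied or has $a_z\le1$. By Lemma 2.4, the stopping site has $1/\Gamma\le a_z\le\Lambda$, and there are $R^{d-o(1)}$ stopping sites. If $\ell>3w$, those that are not anchored are occupied and $\ell$-separated. They are negligible for a sufficiently large $\ell=R^{o(1)}$.

Take $K=0$, and $\varepsilon$ much smaller than the lower bound for these $a_z$. By the pigeonhole principle there is $\xi\gg\varepsilon$ such that either $N_1\ge R^{d-o(1)}$, or $\xi\le2$ and $N_0\ge R^{d-o(1)}$.

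By Corollary 2.6, Lemma 3.3 applies with $\vartheta=1$ and $k=\lfloor R^{d-1/4}\rfloor$. It shows that both counts are at least $R^{d-o(1)}$ and that $\ln(N_0/N_1)\sim\xi$. By (2.3), it also applies with $\vartheta=\theta$ and $k=\lfloor\delta y/(\xi+1)\rfloor$. This gives $\ln(N_0/N_1)\sim\theta\xi$, a contradiction. $\square$

Consequently, (3.4) and (3.5) hold with $\vartheta=1$ and with $\Gamma k$ smaller than any prescribed quantity $R^{d-1-o(1)}$. They are used in this form from now on.

### 3.3. Simplicity of the PE

Fix $\ell=32b$. Let $\tau$ be a negative power of $\ln R$, so small that $b^d\tau\to0$ and the upper bounds in Lemma 3.5 hold. Put $e_{[z]}=\|u\|^2_{H^1([z])}$.

**Lemma 3.5.** *For either value of $K$, a typical configuration has at least $R^{d-1}/\Lambda$ anchored sites with $1/\Lambda\le e_{[z]}\le\tau$. At these sites $|a_z^{\pi,\pi'}(f_1)|\le1/\ln R$ for all patterns. For $K=0$ they also satisfy $a_z\ge1/\Lambda$.*

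These sites are called *active*.

**Proof.** Call a vacant grid cube of side $b$ *idle* if $e_z\le\tau$ throughout it. Suppose that there are $k=\lceil R^{d-1}b^{-2d}\rceil$ idle cubes. Consider the move that resamples them, with the backward procedure emptying them. Its cost is $-\nu kb^d$, and $\iota\le Ck\ln L$. Subtracting the fields $T_zu$ shows that it lowers $M$ by at most $Ckb^d\tau\le k$. Then (2.6) contradicts Lemma 3.4. So there are fewer than $k$ idle cubes.

Let $\mathcal I$ consist of the sites with $e_{[z]}>\tau$ or $\operatorname{Dist}(z,D)\le10b$. By Lemma 2.1, $|\mathcal I|\ge|D|\ge cR^d$. Also $|\mathcal I|\le\Lambda R^{d+2}<L^d/2$. By the discrete isoperimetric inequality, at least $cR^{d-1}$ sites $z\notin\mathcal I$ are adjacent to $\mathcal I$. All but $o(R^{d-1})$ of them have no idle cube within distance $12b$, and so they have a site with $e_{[\cdot]}>\tau$ within that distance.

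Walk from $z$ to such a site, and stop just before $e_{[\cdot]}$ first exceeds $\tau$. The stopping site is anchored, because every grid cube of side $b$ near $z$ contains a grain. It has $e_{[\cdot]}\ge1/\Lambda$ by Lemma 2.4(c). Each stopping site is obtained at most $Cb^d$ times.

The last two assertions follow from Lemma 2.4(c) and from Lemma 3.1(a), in which $\Gamma$ is now a power of $\ln R$ independent of $\tau$. $\square$

The next lemma, proved in Appendix B, says that local changes can tell any two flows apart.

**Lemma 3.6.** *Let $K=K_*$ and let $z$ be active. Let $f_2\in\mathcal E$ be a unit eigenfunction orthogonal to $f_1$, with $\|u_\omega(f_2)\|_{H^1(z+\ell Q)}\le\Lambda$. Then there are patterns $\pi_0\subset\pi_1$ such that the largest value $a^+$ and the smallest value $a^-$ of $a_z^{\pi_0,\pi_1}$ at the three vectors $f_1$, $f_2$, $(f_1+f_2)/\sqrt2$ satisfy*
$$a^+\ge(1+c)a^-,\qquad a^+\ge1/\Gamma.$$

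**Lemma 3.7.** *For large $t$, typical configurations have $M^{(2)}<h-\Theta$.*

**Proof.** Otherwise, by Lemma 2.4(a), Lemma 3.6 applies to all but $\Lambda\Theta$ active sites. The number of patterns is $R^{o(1)}$. Hence $R^{d-1-o(1)}$ active sites share their actual pattern $\pi$, the patterns $\pi_0,\pi_1$, and the vectors $f^\pm$ at which $a^\pm$ are attained. Use the label
$$x_z=\big(a_z^{\emptyset,\pi}(f_1),\ a_z^{\emptyset,\pi_0}(f_1),\ a_z^{\pi_0,\pi_1}(f^-),\ a_z^{\pi_0,\pi_1}(f^+)\big),$$
with $\varepsilon$ much smaller than the lower bound for $a^+$. There is a vector $\xi$ such that
$$N_\pi\ge R^{d-1-o(1)},\qquad \xi_1,\xi_2,\xi_3\le1,\qquad \xi_4\ge(1+c)\xi_3,\qquad \xi_4\gg\varepsilon.$$
By (3.5), $N_\emptyset\ge R^{d-1-o(1)}$. By (3.4), the same bound then holds for $N_{\pi_0}$. On the other hand, (3.4) for the third coordinate and (3.5) for the fourth give
$$N_{\pi_0}\le e^{-c\xi_4}N_{\pi_0}+\Gamma k .$$
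This is impossible if $k=R^{d-1-o(1)}$ is small enough. $\square$

### 3.4. Proof of Theorem 1.2

Suppose that $\Phi$ is not resolved at scale $1$, and let $h$ be a contact level. No description length can be afforded on this scale. A single move is therefore used for all configurations.

Take $K=0$. Active sites have $\tau_1\le a_z\le1/\ln R$ for some $\tau_1=1/\Lambda$. Choose $\varepsilon\asymp\tau_1^2$. In each configuration, compute the labels $a_z$ from its own ground state, with any fixed convention in case of multiplicity. The forward procedure has three steps.

1. Choose $\xi\in\sigma\mathbb Z\cap[\tau_1,2/\ln R]$ with probability proportional to $N_0+N_1$.
2. Choose $j=\lfloor\delta/(2\xi)\rfloor\le\Lambda$ vacant anchored sites independently, with probabilities proportional to $\psi_z$.
3. Occupy these sites.

The backward procedure is the same with "vacant" and "occupied" interchanged.

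Let $\omega$ be typical. By Lemma 3.5, with probability $1-o(1)$ the chosen $\xi$ has $N_0+N_1\ge R^{d-1}/\Lambda$. By (3.4) and (3.5), each of the two counts is then at least $R^{d-1}/\Lambda$, and
$$\ln(N_0/N_1)\sim\xi. \tag{3.7}$$
So each site has probability at most $\Lambda R^{1-d}$ of being drawn. With probability $1-o(1)$, the chosen sites are more than $3\ell$ apart, satisfy (3.3), and have $\psi_z\ge L^{-d}$. With the same probability, each of them has $t_z\le R^{-1/5}$ relative to the other $j-1$ changes, since only $\Gamma R^{2/5}$ sites violate this. Assume all these properties.

Applying Lemma 3.1 to the changes one at a time gives
$$M(\omega')\ge M_{f_1}(\omega')=M-j(\xi+O(\varepsilon))+o(1)\ge h-\delta/2-o(1). \tag{3.8}$$

To find the cost, the labels of $\omega'$ must be compared with those of $\omega$. Put $\mathcal H'=1+(M(\omega)-A_{\omega'})/\Theta$. By Lemma 3.1(a) and (3.3),
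$$-\gamma\mathcal H\le\mathcal H'-\mathcal H\le\gamma\mathcal H,\qquad \gamma=\Gamma/\Theta.$$
By Lemma 3.7, $\mathcal Hf_1=f_1$ and $\mathcal H\ge2$ on $f_1^\perp$. Let $f_1'$ be the lowest eigenvector of $\mathcal H'$, with eigenvalue $\mu\le1+\gamma$, and let $g$ be its component in $f_1^\perp$. Then
$$\tfrac13\langle g,\mathcal Hg\rangle\le\langle g,(\mathcal H-\mu)f_1'\rangle=\langle g,(\mathcal H-\mathcal H')f_1'\rangle\le C\gamma\langle g,\mathcal Hg\rangle^{1/2}.$$
Thus $f_1'=\pm f_1+O(\gamma)$ in the norm defined by $\mathcal H$.

By Lemma 3.1 and (3.3), the labels of $\omega$ and $\omega'$ differ by at most $\Gamma/\Theta$, except at $2R^{d-3/2}$ sites. The chosen sites are not among the exceptions, because the form at $z$ does not depend on the state of $z$.

Hence the weights of the chosen sites, the counts $N_0,N_1$, and the probability of choosing $\xi$ all change by factors $1+O(R^{-1/20})$. By (3.7), the cost is
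$$j\ln(N_1/N_0)+o(1)=-\delta/2+o(1).$$
Now (2.5) and (3.8) give $\Phi(h-\delta/2-o(1))\le\Phi(h)-\delta/2+o(1)$. In view of (2.3), this means $\theta\ge1$.

Exchanging the two procedures gives in the same way $\Phi(h+\delta/2-o(1))\le\Phi(h)+\delta/2+o(1)$, so $\theta\le1$. This contradicts $\theta\neq1$.

Thus $\Phi$ is resolved at scale $1$, which proves the first assertion. Together with Lemma 2.2, it shows that every $h\sim h_0$ satisfies (2.4). The second assertion therefore follows from Lemma 3.7. $\square$

## 4. Reduction to independent boxes

Let $s_0\asymp\ln R$. Call a grid cube of side $c_0R$ *deep* if it is more than half covered by $D_{s_0}$. By (1.3) and (2.1), $c_0$ can be fixed so that fields vanishing on the grains satisfy
$$\|v\|_X^2\le\tfrac18R^2\|\nabla v\|_X^2\quad\text{on every cube }X\text{ that is not deep}. \tag{4.1}$$
A *small cube* is a cube of cells with side $L_0\asymp L^{1/(d+2)}$.

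**Lemma 4.1.** *Consider the torus, or a cube of cells with side between $t$ and $2t$ under the Dirichlet condition. The following holds outside an event of probability $O(t^{-2d})$.*

*Let $u$ be a unit eigenfield with eigenvalue $\lambda\le2R^{-2}$, and put $\mathcal Q(v)=\|\nabla v\|^2-\lambda\|v\|^2$. For each deep cube $X$ there is an admissible field $u_X$ supported in a small cube. It equals $u$ within distance $R^2$ of $X$, and it equals $u$ or $0$ on every other deep cube. Moreover, $\|u_X\|\le2$ and*
$$\sum_X|\mathcal Q(u_X)|\le R^{-3d}\lambda. \tag{4.2}$$

**Proof.** By (2.2), a given cube is deep with probability at most $t^{-c}$. As $L=t^{o(1)}$, one may assume that each cube of side $L$ meets at most $C$ deep cubes.

One may also assume that $D_{s_0}$ covers a fraction at most $R^{-2d}$ of each grid cube of side $R^4$. Indeed, $k$ vacant cubes of side $s_0$ occur there with probability at most $(CR^{4d}p^{s_0^d})^k\le e^{-k}$.

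Surround $X$ by concentric shells $O_j$ of size $2^jR^4$, composed of these grid cubes and contained in a small cube. Discard the first few shells, those meeting deep cubes, and those whose size is comparable to the distance from their center to a face of the domain. Only boundedly many shells are discarded. So there remain $2n+1$ consecutive shells with $n\ge(\ln R)^{d+4}$. Their intersections with the domain are connected unions of boundedly many boxes, with sides and overlaps comparable to the size of the shell. Hence (1.4) holds in them uniformly.

Cut $u$ off across $O_j$, and subtract $T_zu^\circ$ for the grains in $O_j$. Call the result $u^j$, and put $I_j=\|\nabla u\|^2_{O_j}$. By (1.4) with $Z=D_{s_0}\cap O_j$, (2.1) and (4.1),
$$\|\nabla u^j\|^2_{O_j}\le Cs_0^{d+2}I_j .$$
Testing the eigenvalue equation with $u^j-u^i$ and using (4.1) gives
$$\sum_{i<k<j}I_k\le Cs_0^{d+2}(I_i+I_j).$$
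By the hole-filling iteration [13], the middle shell carries a fraction at most $\exp(-c\ln^2R)$ of the energy in the small cube.

Let $u_X$ be the field cut off across the middle shell. By the eigenvalue equation,
$$\mathcal Q(u_X)=[u_X-u,u_X]-\lambda\langle u_X-u,u_X\rangle,$$
and this is an integral over that shell only. The small cubes have bounded overlap, so (4.2) follows. $\square$

**Proof of Theorem 1.1.** Put $h_t=\inf\{h:\Phi(h)\ge d\ln(t/L)\}$ and $E_t=\beta/h_t$. By Lemma 2.2, $h_t\sim h_0$. By Theorem 1.2,
$$\mathbf P\{M\ge h_t+s\}\sim e^{-s}(L/t)^d. \tag{4.3}$$
The level of a cube will mean the level of its Dirichlet PE. Grid cubes of side $L$ are called *tiles*.

(a) *The law of a tile.* The torus contains $(L/L_0)^d$ independent small cubes, whose levels do not exceed $M$. So a small cube reaches the level $h_t+s$ with probability $O((L_0/t)^d)$.

By (4.1), the deep cubes carry at least half the mass of the eigenfield in Lemma 4.1. By (4.2), some small cube therefore has level at least $\beta/\lambda-1/R$.

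On the torus, $O(L^{d-1}L_0)$ small cubes cross the boundary of the fundamental tile. Their contribution is negligible because $L_0^{d+1}=o(L)$. Hence (4.3) also holds for the level of a tile.

Tiles are independent. It follows that the positions, divided by $t$, and the levels, minus $h_t$, of the tiles contained in $tQ^0$ converge to the Poisson process with intensity $dx\,e^{-s}ds$. By the min-max principle, the $k$th level of $F_t$ is at least the $k$th highest level of these tiles.

(b) *There are no other eigenvalues.* Enlarge $tQ^0$ to a cube of cells, which can only raise the levels. Fix $s$. By (a), (2.2) and Theorem 1.2, the following statements hold with probability $1-o(1)$.

- Each small cube that meets the domain and has level at least $h_t+s-1$ lies in a tile contained in $tQ^0$.
- No such tile has level above $h_t+\ln R$.
- Each such tile with level at least $h_t+s-1$ has second level below $h_t-\Theta/2$, and contains at most $(\mathcal S^{d/2}+o(1))R^d$ sites of $D$.

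Let $\varphi_1,\dots,\varphi_m$ be the unit principal eigenfields of the tiles in $tQ^0$ with level at least $h_t+s-1/R$, in decreasing order of level. The number $m$ is tight. By Lemma 2.1, each $\varphi_j$, after translation and rescaling, lies within $o(1)$ of $\mathfrak M$ and is concentrated in a ball of radius $o(R^2)$. Choose a deep cube $X_j$ meeting this ball. The small cube around $X_j$ has level at least $h_t+s-1$, as one sees by applying the cutoff of Lemma 4.1 to $\varphi_j$ in its tile. So this small cube lies in the tile.

Let $u$ be a unit eigenfield of the enlarged cube with level at least $h_t+s$. By (a), its level is at most $h_t+2\ln R$. If the small cube of $X$ lies in none of the $m$ tiles, then $\mathcal Q(u_X)\ge c\lambda R^{-d-1}\|u_X\|^2$. By (4.2), all these $X$ together carry mass $o(1)$.

If it lies in the $j$th tile, write $u_X=c_X\varphi_j+g$ with $g\perp\varphi_j$. Then
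$$\mathcal Q(u_X)\ge\lambda R^{-d}\big(c\Theta\|g\|^2-C\ln R\big),$$
so $\|g\|=o(1)$. In particular, $\|u\|_X=o(1)$ unless $X$ is within distance $o(R^2)$ of $X_j$.

Thus $v=u-\sum_ju_{X_j}$ has mass $o(1)$ on the deep cubes. Also $\mathcal Q(v)=\sum_j\mathcal Q(u_{X_j})=o(\lambda)$. By (4.1), $\|v\|=o(1)$. So every such eigenfield lies within $o(1)$ of the span of $\varphi_1,\dots,\varphi_m$, and at most $m$ eigenvalues have level at least $h_t+s$.

(c) *Conclusion.* Apply (b) on finite grids of values of $s$ with arbitrarily small mesh. It follows that, for each fixed $k$, the $k$th level of $F_t$ and the $k$th highest tile level differ by $o(1)$ in probability. Since $\beta/\lambda-h_t=h_t(E_t/\lambda-1)$, this proves assertion (a) of the theorem, with $x_{t,j}$ the center of $\varphi_j$.

Finally, the sum of the Rayleigh quotients of $\varphi_1,\dots,\varphi_k$ exceeds $\lambda_{t,1}+\dots+\lambda_{t,k}$ by $o(\lambda_{t,k+1}-\lambda_{t,k})$ in probability. Hence their span approaches that of $u_{t,1},\dots,u_{t,k}$. Induction on $k$ gives $u_{t,k}=\pm\varphi_k+o(1)$ in $L^2$, which proves assertion (b). $\square$

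## Appendix A. Proof of Lemma 2.4

(a) For a cube of cells $B$, let $v_B$ be the free field in $B$ with the boundary values of $v$, the grains being ignored. Put
$$\alpha(B)^2=|B|^{-1}\|\nabla(v-v_B)\|^2_B,\qquad \bar v=\max_z\|v\|_{z+Q}.$$
Take disjoint cubes $B\subset\mathcal C$ of side $s$, with union $J$, and replace $v$ by $v_B$ in each of them. Since $\sqrt\beta|f|\le2R^{-2}|v|$, formula (1.2) gives
$$M(\omega\setminus J)\ge M-Y+\sum|B|\big(\alpha(B)^2-Cs\bar vR^{-2}\alpha(B)\big).$$
By (iii), therefore,
$$\sum|B|\alpha(B)^2\le C\big(Y+\ln L+|J|\ln(e|\mathcal C|/|J|)+|J|s^2\bar v^2R^{-4}\big). \tag{A.1}$$
If the proviso in (iii) fails, this still holds, because the left-hand side is at most $\|\nabla v\|^2\le2h_0$.

Choose a smooth radial kernel $\phi$ supported in the unit ball, with $\int\phi=1$ and $\int|x|^2\phi=0$. Convolution with $\phi_s=s^{-d}\phi(\cdot/s)$ reproduces biharmonic functions. Let $\alpha_s(z)=\alpha(B)$ for a cube $B$ centered at $z$ with side about $10(1+s)$. On $z+Q$, for $s\ge c$,
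$$|(\phi_{2s}-\phi_s)*v|+s|(\phi_{2s}-\phi_s)*\nabla v|\le Cs\alpha_s(z),\qquad\|v-\phi_1*v\|_{H^1(z+Q)}\le C\alpha_1(z). \tag{A.2}$$

For a single cube and $\mathcal C$ of side $CR$, (A.1) gives
$$s\alpha_s(z)\le C\big(\sqrt{Y+\ln L}+s\sqrt{\ln(CR/s)}+s^2R^{-2}\bar v\big).$$
Sum (A.2) over dyadic $s\le cR$ and use $|\phi_{cR}*v|\le CR$. For small $c$ the terms containing $\bar v$ are absorbed, so $\bar v\le CR+\Lambda\sqrt Y$.

In the same way, $\|\nabla v\|_{z+Q}\le C+C\sum_s\alpha_s(z)\le\Lambda\sqrt{1+Y}$.

For the last assertion, fix $s$ and apply (A.1), with $\mathcal C$ the whole torus, to a maximal disjoint family of cubes with $\alpha_s^2>\Lambda(1+Y/\Theta)$. If $\Lambda$ is large, their total volume is at most $C\Theta$. So at most $C\Theta$ sites are exceptional for each dyadic $s$.

(b) The first bound follows from (a) by chaining cells to the nearest grain.

For the second, choose a maximal $100s$-separated family of grains $z_j$ within distance $s$ of $\mathcal C$. It has at most $C|\mathcal C|s^{-d}$ members. For $s'\le s$, (A.1) gives
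$$\sum_j\alpha_{s'}(z_j)^2\le Cs'^{-d}\ln L+C|\mathcal C|s^{-d}\ln s .$$
At the center $x_j$ of a ball inside the $j$th grain, $\phi_c*u=0$. Hence (A.2) gives $|\phi_s*u(x_j)|^2\le Cs\sum_{s'\le s}s'\alpha_{s'}(z_j)^2$, the sum being dyadic. Poincaré's inequality on balls of radius $Cs$ about the points $x_j$ now bounds the integral by
$$Cs^2\|\nabla u\|^2+Cs^{d+1}\ln L+C|\mathcal C|s^2\ln s\le C|\mathcal C|s^2\ln s.$$

(c) Let $u^-$ and $u^+$ be the solutions with force $\lambda u$ when $z$ is vacant and occupied, respectively. One of them is $u$, and $a_z=\|\nabla(u^--u^+)\|^2$. If $z$ is vacant, then $a_z\le\|\nabla T_zu\|^2$. If it is occupied, then $a_z=\lambda\langle u,g\rangle-[u,g]$ with $g=T_z(u^--u)$. In both cases $a_z\le\Lambda e_z$.

On $z+7Q$, the $H^1$ norm of $u^--u^+$ is at most $\Lambda\sqrt{a_z}$, and the force has norm $O(1/R)$. Subtract from $u^-$ a particular solution of size $O(1/R)$. The result is free in the connected set obtained from $z+7Q^0$ by deleting the cubes $z'+\overline{Q_1}$, $z'\ne z$. On $z+W$ its norm is at most $\Lambda\sqrt{a_z}+C/R$.

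Now (1.5) and (b) give the required bound on $z'+(Q\setminus Q_2)$. Testing the eigenvalue equation with $T_{z'}u$ extends it to the whole cell. $\square$

## Appendix B. Proof of Lemma 3.6

Let $z=0$, let $B_\rho$ be the ball of radius $\rho$ about $0$, and note that $\ln\Lambda\asymp K^{1/10}$. Empty the block, and let $v$ be the complex solution with data $f_1+if_2$. Its $H^1$ norm near the block is at most $\Lambda$.

By Lemma 2.4(a), the force contributes a particular solution of size $\Lambda/R$ there. This is negligible against all the quantities below, which are at least $1/\Gamma$. So $v$ is treated as free in $B_{K-d}$.

*Growth in the empty block*

Restoring the grains changes $v$ locally by at most $\Lambda\|v\|_{H^1([0])}$. Since the site is active, $\|v\|_{H^1([0])}\ge1/\Lambda$. A bounded number of applications of (1.5) at unit scale then gives $\sup_{B_{K-4d}}|v|\ge1/\Lambda$.

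Let $v_j$ be the homogeneous Taylor components of $v$, and put $\mathcal N(\rho)=\max_j\sup_{B_\rho}|v_j|$. Write $v$ as a harmonic function plus $|x|^2$ times a harmonic function, and expand both in spherical harmonics. This gives
$$K^{-C}\sup_{B_{\rho-1}}|v|\le\mathcal N(\rho)\le K^C\sup_{B_{\rho+1}}|v|,\qquad2\le\rho\le K-2d .$$
Thus $\mathcal N$ lies between $1/\Lambda$ and $\Lambda$ at $\rho=K-3d$ and at $\rho=K-2d$. Since $\ln\mathcal N$ is convex in $\ln\rho$, its slope is at most $CK\ln\Lambda$ for $\rho\le K-3d$. Therefore
$$m:=\sup_{B_{K/2}}|v|\ge\Lambda^{-K}=R^{-o(1)},\qquad\sup_{B_{K/2+10d}}|v|\le\Lambda m .$$

*Construction of a nearly constant flow*

Place one grain at a site $y$ nearest to a point where $m$ is attained. Let $g$ be the resulting change of $v$. By (1.5), $\|v\|_{y+W}\ge m/\Lambda$. Hence $\|\nabla g\|^2=-[g,T_y\bar v]$ lies between $m^2/\Lambda$ and $\Lambda m^2$, where the bar now denotes complex conjugation.

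Let $P$ be the Taylor polynomial of $\bar v$ at $y$, of degree a large multiple of $\ln\Lambda$. It is a free field. The Taylor series converges geometrically on the cell, so $|[g,T_yP]|\ge m^2/\Lambda$.

Cut $P$ and $g$ off across a shell $O$ about $y$ of size $K/(10d)$. Then $[g,P^\circ]=[g,T_yP]$ and $[g^\circ,P]=0$. The difference of the two left-hand sides is an integral over $O$, where $|P|\le\Lambda^{\ln K}m$. Thus $\|g\|_{H^1(O)}\ge\Lambda^{-\ln K}m$.

Choose a ball $B^*$ of radius $K/10$ whose double $2B^*$ lies in $B_{K/2}$, at distance at least $K/10$ from $y$. By (1.5) at scale $K$, $\sup_{B^*}|g|\ge\Lambda^{-\ln K}m$. So one of the fields $v$ and $v+g$, call it $v^*$, satisfies
$$\sup_{B^*}|v^*|\ge\Lambda^{-\ln K}m,\qquad\sup_{2B^*}|v^*|\le\Lambda m .$$
Let $\omega^*$ be the corresponding configuration.

Increase the radius of $B^*$ in steps of $\sqrt K$. Since $\ln K\ln\Lambda=o(\sqrt K)$, the supremum of $|v^*|$ grows by a factor less than two at some step. Near the maximum point there is then a site, taken as the new origin, such that
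$$|v^*(0)|\ge1/\Gamma,\qquad|v^*|\le C|v^*(0)|\ \text{ on a vacant ball }B_\varrho,\quad \varrho\asymp\sqrt K.$$
On bounded sets $|\nabla v^*|\le CK^{-1/2}|v^*(0)|$. For $f$ in the span of $f_1,f_2$, let $V(f)\in\mathbb R^d$ be the value at $0$ of the corresponding real flow.

*Interaction of two grains*

Let $E(x)=c_d|x|^{-d}x\otimes x+e(|x|)I$, $c_d>0$, be the fundamental tensor of the Stokes system ([5], Section IV.2). Fix a finite set of sites $\kappa\ni0$. By duality, adding grains at $\kappa$ lowers $M_f$ by
$$a^\kappa(f)=\sup_{\mu\in L^2(\kappa+W)}\big(2\langle\mu,u_{\omega^*}(f)\rangle-\langle\mu,G_{\omega^*}\mu\rangle\big).$$
Let $\|\mu\|_*$ be the norm of $\mu$ as a functional on the fields in a fixed ball containing these grains. Then
$$c\|\mu\|_*^2\le\langle\mu,G_{\omega^*}\mu\rangle\le C\ln\ell\,\|\mu\|_*^2,\qquad \ln\ell\asymp K^{1/10}.$$

The field $G_{\omega^*}\mu-E*\mu$ is free in $B_\varrho$, with energy at most $CK^{1/10}\|\mu\|_*^2$ there. So its gradient is $O(K^{-1/3}\|\mu\|_*)$ on bounded sets. By symmetry of the two kernels, with $F=\int\mu$,
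$$\langle\mu,G_{\omega^*}\mu\rangle=\langle\mu,E*\mu\rangle+F\cdot HF+O(K^{-1/3}\|\mu\|_*^2).$$
Here $H$ is the symmetric matrix that makes the formula exact for constant densities on $W$. For $d\ge3$, Sobolev's inequality gives $H\to0$. For $d=2$ one has $c\ln K\le H\le CK^{1/10}$; the lower bound follows by cutting off a linear stream function logarithmically in $B_\varrho$.

Define the matrix $Z_\kappa$ by $F\cdot Z_\kappa F=\inf\{\langle\mu,E*\mu\rangle:\int\mu=F\}$. For unit $f$ it follows that
$$a^\kappa(f)=V(f)\cdot(Z_\kappa+H)^{-1}V(f)+O(K^{-1/3}|v^*(0)|^2). \tag{B.1}$$

Write $Z=Z_{\{0\}}$ and $Z_x=Z_{\{0,x\}}$. Densities $\mu_1,\mu_2$ on the two grains, with totals $F_1,F_2$, interact through
$$F_1\cdot E(x)F_2+O(|x|^{1-d}\|\mu_1\|_*\|\mu_2\|_*).$$
For large $|x|$ the matrix $Z-E(x)$ is uniformly positive, so to leading order the minimum is attained at $F_1=F_2$. Hence
$$Z_x=\tfrac12(Z+E(x))+O(|x|^{1-d}).$$

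The linear map $\mathcal F(f)=(Z+H)^{-1}V(f)$ has norm $|\mathcal F|\ge cK^{-1/10}|v^*(0)|$. For fixed $x$, (B.1) and the resolvent identity give
$$a^{\{0,x\}}(f)-a^{\{0\}}(f)=\mathcal F(f)\cdot S_x\mathcal F(f)+o(|\mathcal F|^2), \tag{B.2}$$
where
$$S_x=\begin{cases}ZZ_x^{-1}Z-Z=Z-2E(x)+O(|x|^{1-d}),&d\ge3,\\ Z-Z_x=\frac12(Z-E(x))+O(|x|^{-1}),&d=2.\end{cases}$$

Normalized differences $S_x-S_{x'}$ with $|x|\sim|x'|\to\infty$ show that the linear span of the matrices $S_x$ contains $\mathbf n\otimes\mathbf n-\mathbf n'\otimes\mathbf n'$ for all unit vectors $\mathbf n,\mathbf n'$. Since $S_x$ has positive trace for large $|x|$, finitely many of the $S_x$ span all symmetric matrices.

Suppose that $\mathcal F^{T}S_x\mathcal F$ were a scalar $2\times2$ matrix for each of them. Then so would be $\mathcal F^T(\mathbf n\otimes\mathbf n)\mathcal F$ for every $\mathbf n$. This matrix has rank at most one, so $\mathcal F=0$.

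By compactness, for one of these finitely many $x$ the form (B.2) lies at distance at least $c|\mathcal F|^2$ from the scalar forms. It is non-negative and at most $C|\mathcal F|^2$, and it is determined by its values at $f_1$, $f_2$ and $(f_1+f_2)/\sqrt2$. Since $|\mathcal F|\ge1/\Gamma$, the patterns of $\omega^*\cup\{0\}$ and $\omega^*\cup\{0,x\}$ have the required properties. $\square$
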